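\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Lemma}{Lemma}
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Conjecture}[Lemma]{Conjecture}
\newcommand{\bV}{{\mathbf V}}
\newcommand{\bE}{{\mathbf E}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\con}{\leftrightarrow}
\newcommand{\ncon}{\nleftrightarrow}
\newcommand{\var}{\mathrm{var}}
\def\Ex{\mathbb{E}}
\def\tEx{\widetilde{\mathbb{E}}}
\def\Pr{\mathbb{P}}
\def\ind{\mathbf{1}}
\newenvironment{proof}{\par\noindent{\em Proof.} }{\hfill$\square$\par\medskip}

\begin{document}

\title{Uniqueness of the Giant Component at All Times in Bond Percolation on Finite Transitive Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Open the edges of a large connected vertex-transitive graph, with $N$ vertices and bounded degree, in random order.
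We prove that the giant component is unique at all times if and only if the diameter is $o(N/\log N)$.
This settles a conjecture of Alon, Benjamini and Stacey.
Under the same condition the density of the giant converges, uniformly in time, to the percolation function of the local limit.
The main tool is a new inequality for disconnection probabilities on arbitrary finite weighted graphs.
\end{abstract}

\section{Introduction}

Let $(\bV,\bE)$ be a finite graph with edge-weights $w_e$, and suppose that each edge $e$ opens at the first point of its own Poisson process of rate $w_e$.
At time $t$ we see bond percolation with probabilities $p_e = 1-e^{-tw_e}$.
Its connected components are called {\em clusters}. Write $K_x = K_x(t)$ for the cluster of $x$, and $C(t)$ and $C^{[2]}(t)$ for the two largest cluster sizes.

Our main result concerns connected vertex-transitive graphs $G_n = (\bV_n,\bE_n)$ with unit weights, degrees at most a fixed $d$, and $|\bV_n| \to \infty$.
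The relevant condition is
\begin{equation}
\mathrm{diam}(G_n) = o\bigl(|\bV_n|/\log|\bV_n|\bigr).
\label{hypo}
\end{equation}
Say that $G_n \to G$ {\em locally} if, for each $r$, the balls of radius $r$ in $G_n$ are eventually isomorphic, as rooted graphs, to those of the infinite transitive graph $G$.
Every subsequence of $(G_n)$ has a locally convergent subsequence.
Let $\theta(t)$ be the probability that a given vertex of $G$ lies in an infinite cluster at time $t$, with $\theta(\infty) = 1$.

\begin{Theorem}
\label{T1}
(a) If (\ref{hypo}) holds then
\[ \sup_{t \ge 0} C^{[2]}_n(t)/|\bV_n| \to_p 0 . \]
(b) If (\ref{hypo}) holds and $G_n \to G$ locally, then $\theta$ is continuous on $[0,\infty]$ and
\[ \sup_{t \ge 0} \bigl|\, C_n(t)/|\bV_n| - \theta(t) \,\bigr| \to_p 0 . \]
(c) If (\ref{hypo}) fails then there are $\eps > 0$ and deterministic times $t_n$ such that
\[ \limsup_n \Pr\bigl(C^{[2]}_n(t_n) \ge \eps |\bV_n|\bigr) > 0 . \]
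\end{Theorem}

Conjecture 1.1 of Alon, Benjamini and Stacey \cite{ABS} is the weaker form of (a) in which the supremum is outside the probability.
The form stated here is the ``unique giant component'' property of Aldous \cite{aldous}.
Elongated tori were known to violate it, and (c) says that so does every sequence excluded by (\ref{hypo}).

Uniqueness was proved for expanders in \cite{ABS}.
Easo and Hutchcroft \cite{EH} proved it for all sparse transitive graphs at times strictly above the threshold for a giant, and announced concentration and locality of the density in that regime.
Easo \cite{easo}, building on \cite{EH-local}, showed that this threshold is the critical point of the local limit, unless a subsequence of the rescaled graphs converges to a circle.
A recent preprint \cite{openai} proves that infinite transitive graphs with $p_c<1$ do not percolate at criticality.
For $\mathbb Z^d$ this also follows from the reduction of Kozma and Nitzan \cite{KN} and the recent proof of their conjectured inequality (see \cite{gouere}).
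Taken together, these results give the conclusion of the conjecture for sequences that stay away from the circle.
They do not treat long thin graphs, such as the product of a long cycle with a much smaller transitive graph, and those are the graphs for which (\ref{hypo}) matters.
Our proof handles all cases at once and uses none of these results.
(In particular it re-derives the continuity of $\theta$, which we do not claim as new.)

The proof rests on a result that needs no symmetry.
For percolation on a finite weighted graph at time $1$, and sets of vertices $A,B$, write
\[ F(A,B) := - \log \Pr(A \ncon B) , \]
where $A \con B$ means that an open path joins $A$ to $B$.
When $A$ and $B$ partition the vertices, $F(A,B)$ is the weight of the cut between them.

\begin{Theorem}
\label{T2}
Let $A,B$ be disjoint non-empty sets of vertices in a finite weighted graph, and let $0<\eta < 1/4$.
Let $Y$ be a non-empty set such that $\Pr(y \ncon A \cup B) \le \eta$ for every $y \in Y$.
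Then $A \cup B \cup Y$ has a partition into sets $A' \supseteq A$ and $B' \supseteq B$ with
\[ F(A',B') + 1 \le 3\, |Y|^{104/L}\, (F(A,B) + 1), \qquad L := \log \frac{1}{4\eta} . \]
\end{Theorem}

Taking $Y = \bV$ bounds a disconnection probability in terms of a minimum cut, with no ``sprinkling'' of extra edges.
That is what lets us work at a critical time.
The order $1/L$ of the exponent is best possible (section \ref{sec:example}).
Sprinkling enters only at the end, to reach the threshold (\ref{hypo}) exactly. There we adapt an argument of Diskin, Easo, Radhakrishnan, Sudakov and Tassion \cite{DERST}.

\section{Proof of Theorem \ref{T2}}

The proof has two steps. Multiple edges are allowed, and all $p_e < 1$.

\subsection{Step 1: A monogamy inequality.}

Fix distinct vertices $b, y_1,\ldots,y_k$, called terminals, and put $I = \{1,\ldots,k\}$.
For $U \subseteq I$ write $y_U = \{y_i : i \in U\}$ and
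\[ c(U) := F\bigl(y_U,\ y_{I \setminus U} \cup \{b\}\bigr) . \]

\begin{Lemma}
\label{L-mono}
We have
\[ \sum_{i \in I} \bigl[ c(\{i\}) + c(I) - c(I \setminus \{i\}) \bigr] \le 3\, c(I), \]
and each summand is non-negative.
\end{Lemma}

For minimum cuts in place of $F$, inequalities of this kind are known as ``monogamy of mutual information'' \cite{HHM}.
We will use the following theorem of van den Berg, H\"aggstr\"om and Kahn \cite{BHK}.
Let $S,S'$ be disjoint sets of vertices, and let $\mathcal C_S$ be the set of open edges connected to $S$.
Then, conditionally on $S \ncon S'$, any two increasing functions of $\mathcal C_S$ are non-negatively correlated.
\medskip

\begin{proof}
If each of $y_i$ and $b$ is separated from all other terminals, then $\{y_i,b\}$ is separated from the rest.
So the summands are non-negative by Harris's inequality.

Fix a vertex $z$ that is not a terminal, and put
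$h(U) = \Pr(z \con y_U \mid y_U \ncon y_{I \setminus U} \cup \{b\})$.
We claim that
\begin{equation}
h(U_1) + h(U_2) \le h(U_1 \cup U_2) \quad \mbox{for disjoint } U_1, U_2.
\label{superadd}
\end{equation}
(A similar superadditivity appears in \cite{KN}.)
Let $S_1 = y_{U_1}$ and $S_2 = y_{U_2}$, and let $S_3$ consist of the other terminals.
Let $\nu$ be the law conditioned on $S_1,S_2,S_3$ being pairwise separated.
Given $S_1 \ncon S_2 \cup S_3$, both $\ind_{\{S_2 \ncon S_3\}}$ and the conditional probability of $z \con S_1$ given $\mathcal C_{S_2 \cup S_3}$ are decreasing functions of $\mathcal C_{S_2 \cup S_3}$.
So $h(U_1) \le \nu(z \con S_1)$, and likewise $h(U_2) \le \nu(z \con S_2)$.
Given $S_1 \cup S_2 \ncon S_3$, the event $z \con S_1 \cup S_2$ is increasing and the event $S_1 \ncon S_2$ is decreasing in $\mathcal C_{S_1 \cup S_2}$.
So $\nu(z \con S_1) + \nu(z \con S_2) \le h(U_1 \cup U_2)$, which gives (\ref{superadd}).

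Let $\Psi$ be the right side minus the left side in the lemma.
We show $\Psi \ge 0$ by induction on the number of edges.
Suppose first that all neighbors of $b$ are terminals, and let $w_i$ be the total weight between $b$ and $y_i$.
Let $c_i$ be the value of $F(y_i, y_{I \setminus \{i\}})$ in the graph with $b$ deleted. Then
\[ c(I) = \sum_j w_j, \qquad c(\{i\}) = c_i + w_i, \qquad c(I \setminus \{i\}) = c_i + \sum_{j \ne i} w_j . \]
So the $i$th summand is $2w_i$, and $\Psi \ge 0$.

Otherwise take an edge $bz$ with $z$ not a terminal, and regard everything as a function of its probability $p \in [0,1]$.
The values $p=0$ and $p=1$ correspond to deleting and contracting the edge, so $\Psi(0), \Psi(1) \ge 0$ by induction.
Each $e^{-c(U)}$ is a positive affine function of $p$, and for $0<p<1$
\[ c(U)' = \frac{h(U)}{1-p}, \qquad c(U)'' = (c(U)')^2 . \]
Write $g = c(I)'$, $u_i = c(\{i\})'$, $v_i = c(I \setminus \{i\})'$ and $u = \sum_i u_i$.
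By (\ref{superadd}) we have $u \le g$ and $0 \le u - u_i \le v_i \le g$.
Now $\Psi' = 3g - u - \sum_i (g - v_i)$, and
\begin{align*}
\Psi'' - g \Psi' &= gu - \sum_i u_i^2 - \sum_i (g - v_i) v_i
\ \le\ gu - \sum_i (g-v_i)(u - u_i) \\
&\le 2gu - u \sum_i (g - v_i)
\ =\ u(u-g) + u\Psi' \ \le\ u \Psi' .
\end{align*}
Thus $\Psi' \exp(-\int_0^p (g+u))$ is non-increasing, so $\Psi'$ cannot pass from negative to positive.
Hence $\Psi$ attains its minimum at $p = 0$ or $p = 1$.
\end{proof}

\subsection{Step 2: Doubling the density of terminals.}

We may assume that $Y$ is disjoint from $A \cup B$.
Fix signs $\sigma : Y \to \{+,-\}$.
A multiset $X$ of points of $Y$ splits by sign into $X^+$ and $X^-$.
Call $A \cup X^+$ the {\em plus side} and $B \cup X^-$ the {\em minus side}, and put
\[ Z(X) := \Pr(A \cup X^+ \ncon B \cup X^-) . \]
Let $X$ be a Poisson process with intensity $s$ at each point of $Y$, and define
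\[ f(s) := \min_\sigma \bigl( - \log \Ex Z(X) \bigr) . \]
We will show that
\begin{equation}
f(2s) \le (1 + 24/L)\, f(s) .
\label{double}
\end{equation}

Fix $s$ and a minimizing $\sigma$.
Write $\tEx$ for expectation when the law of $X$ is tilted by $Z(X)/\Ex Z(X)$.
Relative entropy is non-negative, so
\begin{equation}
\tEx [ - \log Z(X) ] \le f(s) .
\label{entropy}
\end{equation}
Let $Q_X$ be the percolation law conditioned on the two sides being separated.
For $y \in Y$, let $\alpha_X(y)$ be the $Q_X$-probability that $y$ is connected to the side of sign $\sigma(y)$, and $\beta_X(y)$ the $Q_X$-probability that it is connected to the opposite side.
Then $Z(X+y) = (1 - \beta_X(y)) Z(X)$.
So Mecke's formula for Poisson processes gives, for $\phi \ge 0$,
\begin{equation}
\tEx \sum_{y \in X} \phi(y, X-y) = s\, \tEx \sum_{y \in Y} (1 - \beta_X(y))\, \phi(y,X) .
\label{mecke}
\end{equation}

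\paragraph{Few vertices are undecided.}
For $y \notin X$ put $\eta_X(y) = \Pr(y \ncon A \cup B \cup X) \le \eta$ and
\[ J_X(y) := \log \frac{1 - \alpha_X(y)}{(1 - \beta_X(y))\, \eta_X(y)} . \]
For $y \in X$ put $J_X(y) = 0$.
Apply Lemma \ref{L-mono} with the minus side contracted to $b$, the other terminals being the distinct points of $X^+$ and the contraction of $A$.
The summand of a point $y \in X^+$ of multiplicity one is exactly $J_{X-y}(y)$.
Doing the same with the sides exchanged, we get $\sum_{y \in X} J_{X-y}(y) \le - 6 \log Z(X)$.
By (\ref{entropy}) and (\ref{mecke}),
\begin{equation}
s\, \tEx \sum_{y \in Y} (1 - \beta_X(y))\, J_X(y) \le 6 f(s) .
\label{J-sum}
\end{equation}

For $y \notin X$, Harris's inequality gives $(1-\alpha-\beta) Z(X) \ge \eta_X(y)\, Z(X+y)$, where we drop the arguments of $\alpha$ and $\beta$.
Therefore
\[ J_X(y) \ge \log\Bigl(1 + \frac{\beta}{(1-\beta)\eta}\Bigr) \ge 0 . \]
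By concavity of the logarithm, $(1-\beta) J_X(y) \ge L \beta$ whenever $\beta \le 1/2$.
Call $y$ {\em settled} if $\alpha_X(y) > 3/4$.
If $y$ is unsettled then $J_X(y) \ge L$, directly from the definition.
Put $e_X(y) = \beta_X(y)$ for settled $y$, and $e_X(y) = 1 - \beta_X(y)$ for unsettled $y$.
Then (\ref{J-sum}) implies
\begin{equation}
s\, \tEx \sum_y e_X(y) \le \frac{6 f(s)}{L}, \qquad
s\, \tEx \sum_y \beta_X(y) \ind_{\{\beta_X(y) \le 1/2\}} \le \frac{6 f(s)}{L} .
\label{singles}
\end{equation}

\paragraph{Few pairs are in conflict.}
Call a cluster {\em free} if it meets neither side.
For settled $y,y'$ of opposite signs, let $\pi_X(y,y')$ be the $Q_X$-probability that they lie in the same free cluster.
For all other pairs put $\pi_X(y,y') = 0$.
If $\pi_X(y,y') > 0$ then $y' \notin X$ and
\[ \pi_X(y,y') = (1 - \beta_X(y'))\, Q_{X+y'}(\EE_{y,y'}), \qquad
\beta_{X+y'}(y) \le \frac{1 - \alpha_X(y)}{1 - \beta_X(y')} \le \frac13 . \]
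Here $\EE_{y,y'}$ is the event that $y'$ is the only vertex of either side (for $X+y'$) in the cluster of $y$.
For a fixed $y$ and fixed sides, these events are disjoint as $y'$ varies, and each connects $y$ to the opposite side.
So (\ref{mecke}), applied in the variable $y'$, gives
$s\, \tEx \sum_{y'} \pi_X(y,y') \le \tEx\, \beta_X(y) \ind_{\{\beta_X(y) \le 1/2\}}$.
Summing over $y$ and using (\ref{singles}),
\begin{equation}
s^2\, \tEx \sum_{y,y'} \pi_X(y,y') \le 6 f(s)/L .
\label{pairs}
\end{equation}

\paragraph{New signs.}
Given $X$, obtain $\sigma'$ from $\sigma$ by reversing the sign of every unsettled vertex.
Let $X'$ be an independent Poisson process of intensity $2s$, signed by $\sigma'$.
Fix a percolation configuration separating the two sides for $X$.
It also separates the two sides for $X'$, provided that $X'$ contains
\begin{itemize}
\item no settled $y$ connected to the old side of sign $-\sigma(y)$;
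\item no unsettled $y$ that fails to be connected to the old side of sign $-\sigma(y)$;
\item no two settled points of opposite signs in the same free cluster.
\end{itemize}
Suppose that the first two conditions exclude $N_1$ points and the third excludes $N_2$ unordered pairs.
If $P,P'$ are independent Poisson variables with means $a,a'$, then $\Pr(PP' = 0) \ge \Ex e^{-a'P} \ge e^{-aa'}$.
So all three conditions hold with probability at least $\exp(-2sN_1 - 4s^2N_2)$.
By Jensen's inequality under $Q_X$,
\[ f(2s) \le - \log Z(X) + 2s \sum_y e_X(y) + 2s^2 \sum_{y,y'} \pi_X(y,y') . \]
Taking $\tEx$ and using (\ref{entropy}), (\ref{singles}) and (\ref{pairs}) proves (\ref{double}).

\paragraph{Iteration.}
Considering the event $X = \emptyset$ shows that $f(1/|Y|) \le F(A,B) + 1$.
At most $3 \log_2 |Y|$ doublings lead to some $s \ge |Y|$, and then
\[ f(s) \le |Y|^{104/L} (F(A,B)+1) . \]
Let $Z^*$ be the largest value of $\Pr(A' \ncon B')$ over partitions as in the theorem.
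A configuration that separates the sides for $Y \setminus U$ also separates them for $Y$, after a suitable choice of signs on $U$.
Hence, for every $\sigma$,
\[ \Ex Z(X) \le \sum_{U \subseteq Y} e^{-s|U|}\, 2^{|U|} Z^* = (1 + 2e^{-s})^{|Y|} Z^* \le e Z^* . \]
So $- \log Z^* \le f(s) + 1$, and Theorem \ref{T2} follows.

\section{Proof of Theorem \ref{T1}}

The proof has six steps. Steps 1--5 give (a) and (b), and Step 6 gives (c).

\subsection{Step 1: Many disjoint trails make disconnection unlikely.}

In a graph of bounded degree, single vertices need not satisfy the hypothesis of Theorem \ref{T2}, even when large sets do.
We create suitable vertices by revealing a sparse family of almost surely open ``seeds'' (almost, in the sense of probability close to $1$).
Seeds go back to \cite{GM}, and are used without sprinkling in \cite{KN}.

We need two standard inequalities for independent variables.
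The first is reverse hypercontractivity \cite{MOS}, in the form $\|T\phi\|_0 \ge \|\phi\|_\lambda$.
It says that if $\omega'$ has a product law and $\omega$ is obtained by resampling each coordinate independently with probability $\lambda$, then for every event $\EE$
\begin{equation}
\Ex [ - \log \Pr(\omega \in \EE \mid \omega') ] \le - \lambda^{-1} \log \Pr(\omega \in \EE) .
\label{RH}
\end{equation}
The second is from \cite{BLM}.
Let $\phi$ be a function of independent variables $\xi = (\xi_e)$, and let $\phi_e$ be its value after resampling $\xi_e$. Then for $x>0$
\begin{equation}
\sum_e \Ex [ (\phi - \phi_e)_+^2 \mid \xi ] \le v \ \mbox{ a.s.} \quad \Longrightarrow \quad
\Pr(\phi > \Ex \phi + x) \le e^{-x^2/4v} .
\label{ES}
\end{equation}

A {\em trail} is a walk with no repeated edge. An {\em $m$-segment} of a trail is the vertex set of $m$ consecutive edges.

\begin{Proposition}
\label{P-trails}
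For each $\eps > 0$ there is $\eta_0(\eps) > 0$ such that the following holds for all $m \ge 1$, all $q \in (0,1/2]$, and all integers $\ell \ge \ell_0(\eps,m,q)$ and $\Phi \le \ell^{1/4}$.
Let $A,B$ be disjoint non-empty sets in a finite weighted graph.
Suppose there are $\Phi$ edge-disjoint trails starting in $A$, with $p_e \ge q$ on all their edges, such that

(i) every $m$-segment $T$ of these trails has $\Pr(T \ncon A \cup B) \le \eta_0$;

(ii) each trail either has length at most $\ell$ and ends in $B$, or is a trail $v_0,\ldots,v_\ell$ with
$F(\{v_i : i \in I\}, B) \ge \Phi$ for all $I \subseteq \{0,\ldots,\ell-1\}$ of size at least $\sqrt{\ell}$.

\noindent Then $F(A,B) + 1 \ge \Phi\, \ell^{-\eps}$.
\end{Proposition}

\begin{proof}
Choose $\eta_0 < 1/24$ so that $208/\log(1/24\eta_0) \le \eps/4$, and write $\eta = \eta_0$.
We may assume $\Phi \ge \ell^{\eps}$.
By splitting edges into parallel edges, we may assume $p_e = q$ on the trails.
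Put $a = (\log \ell)^{-2}$ and $\lambda = q\eta/m$.
Given the configuration $\omega$, {\em mark} the edges of the trails independently, with probability $a$ if open and $a\lambda$ if closed.
Let $\xi$ record the marks.

Given $\xi$, the edges are again independent.
A marked edge is closed with probability at most $\eta/m$ and open with probability at least $q$.
An unmarked trail edge is open with probability in $[q/2,q]$.
Write $F^\xi$ for $F$ under this conditional law.

By Bayes' rule, the conditional law of each edge is at least $\lambda$ times its unconditional law.
So we can generate $\omega$ from $\xi$ by first drawing a configuration $\omega'$, which has the same unconditional law as $\omega$, and then resampling each edge with probability $\lambda$.
Jensen's inequality and (\ref{RH}) give
\begin{equation}
\Ex F^\xi(A,B) \le F(A,B)/\lambda .
\label{Fxi}
\end{equation}

Cut each trail into consecutive blocks of $m$ edges, ignoring any remainder.
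A {\em seed} is the first vertex of a block whose edges are all marked.
Given $\omega$, the blocks yield seeds independently, each with probability at least $\kappa := (a\lambda)^m$.
Call a trail {\em good} if it has the following three properties. Each has probability $1 - o(1)$ as $\ell \to \infty$.

\smallskip
1. {\em Every $m$-segment $T$ has $\phi(\xi) := \Pr(T \ncon A \cup B \mid \xi) \le 2\eta$.}
Indeed, $\phi$ is decreasing in $\xi$.
Bessel's inequality under the conditional law gives $\sum_e p_e(1-p_e) (\partial \phi/\partial p_e)^2 \le 1/4$, where now the $p_e$ are the conditional probabilities.
An unmarked trail edge has $p_e(1-p_e) \ge q/4$, and resampling marks it with probability at most $a$.
So (\ref{ES}) applies with $v = a/q$, and the property fails with probability at most $\ell \exp(-q\eta^2/4a)$.

\smallskip
2. {\em In the list consisting of the start, the seeds and the end of the trail, consecutive entries are at most $\ell_1 := (\log \ell)^{2m+2}$ steps apart.}
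Indeed, except with probability $1/\ell$, every run of $\lceil 2\kappa^{-1} \log \ell \rceil$ blocks yields a seed.

\smallskip
3. {\em If the trail is of the second kind in (ii), its set $S$ of seeds has $F^\xi(S,B) \ge \Phi - 2 \log \ell$.}
Take $j = \lceil \ell^{1/3} \rceil$ disjoint groups of $\lceil \sqrt\ell\, \rceil$ blocks.
Except with probability $je^{-\Phi}$, each group has a block whose first vertex is connected to $B$.
So $\Pr(S \ncon B) \le je^{-\Phi} + e^{-\kappa j} \le \ell e^{-\Phi}$. Now use Markov's inequality.

\smallskip
By (\ref{Fxi}) and Markov's inequality, we can fix $\xi$ such that at least half the trails are good and $F^\xi(A,B) \le 2F(A,B)/\lambda$.
Let $Y$ be the set of seeds of the good trails.
Then $|Y| \le \ell^2$, and $\Pr(y \ncon A \cup B \mid \xi) \le 3\eta$ for $y \in Y$.
Theorem \ref{T2} gives disjoint sets $A' \supseteq A$ and $B' \supseteq B$ which cover $Y$ and satisfy
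\[ F^\xi(A',B') + 1 \le \ell^{\eps/3} (F(A,B)+1) . \]
If some good trail of the second kind has all its seeds in $A'$, then $F^\xi(A',B') \ge \Phi/2$ by property 3, and we are done.
Otherwise, by property 2, every good trail contains a subtrail from $A'$ to $B'$ of length at most $\ell_1$.

Apply the same construction to these subtrails under the conditional law, with $(\ell_1, q/2, 2\eta)$ in place of $(\ell,q,\eta)$.
Property 3 is now vacuous.
There are again at most $\ell^2$ seeds, and Theorem \ref{T2} is used with $6\eta_0$, so we again lose at most a factor $\ell^{\eps/3}$.
We obtain a product law and sets $A'',B''$ for which
\[ F''(A'',B'') + 1 \le \ell^{2\eps/3} (F(A,B)+1) . \]
These sets are joined by at least $\Phi/4$ edge-disjoint trails of length at most $\ell_2 := (\log \ell_1)^{2m+2} = o(\log \ell)$, whose edges have probability at least $q/4$.
Hence $F''(A'',B'') \ge (\Phi/4)(q/4)^{\ell_2} \ge \Phi \ell^{-\eps/3}$.
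\end{proof}

\subsection{Step 2: Two facts about transitive graphs.}

Consider a finite connected transitive graph with $N$ vertices, degree at most $d$ and diameter $D$.
Define its {\em width} to be $W := N/D$, so that (\ref{hypo}) says $W/\log N \to \infty$.
Write $\Lambda(x,r)$ for the ball of radius $r$ about $x$, and $|\Lambda(r)|$ for its size.

Let $S$ be a non-empty set with $|S| \le N/2$, and suppose it has $k$ neighbors outside $S$.
Babai and Szegedy \cite{BS} proved that $|S| \le k(D+1)$.
DeVos and Mohar \cite[Theorem 1.9]{DM} proved the following, provided that $S$ together with its neighbors is connected and $D \ge 31(k+1)^2$.
Either $|S| \le 2k^3 + k^2$, or there are $s,s'$ with $ss' \le k/2$ and a cyclically ordered partition of the vertices into blocks of size $s$, such that adjacent vertices lie in blocks at most $s'$ apart.

\begin{Lemma}
\label{L-geom}
(a) $|\Lambda(r)| \le 3Wr$ for $r \ge 1$.

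(b) A set $S$ with $|S| \le N/2$ has at least $\frac15 \min(|S|^{1/3}, W)$ neighbors outside $S$.

(c) $|\Lambda(r)| \ge Wr/10$ for integers $r$ with $\min(D,2W^3) \le r \le D$.

(d) There is an absolute constant $c>0$ such that, if $W$ is large, any two disjoint sets $A,B \subseteq \Lambda(o,r)$ of size at least $k$ are joined by at least $c \min(k^{1/3},W)$ edge-disjoint paths inside $\Lambda(o,r+W^5)$.
\end{Lemma}

\begin{proof}
(a) A geodesic of length $D$ carries the centers of at least $D/(2r+1)$ disjoint balls of radius $r$.

(b) The bound is subadditive in $|S|$, so we may assume that $S$ together with its neighbors is connected.
If $D < 31(k+1)^2$ then $|S| \le 124k^3$.
Otherwise either $|S| \le 3k^3$, or $D \ge \lfloor N/2s \rfloor/s' \ge N/(3ss')$, which gives $W \le 3k/2$.

(c) This is clear if $|\Lambda(r)| > N/2$.
Otherwise (b) shows that every sphere with radius between $W^3$ and $r$ has at least $W/5$ vertices.

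(d) Let $S$ contain $A$ and avoid $B$, and let $\phi$ count the edges inside $\Lambda(o,r+W^5)$ with exactly one end in $S$.
By Menger's theorem it suffices to bound $\phi$ from below, and we may assume $\phi < W/14400$.
Put $\rho = \min(D, \lceil 2W^3 \rceil)$ and $U = \Lambda(o, r + W^5/2)$.

Join each ordered pair of vertices at distance at most $3\rho$ by a uniformly random geodesic.
By transitivity and (a), the mean number of these geodesics through any vertex is at most $4\rho|\Lambda(3\rho)| \le 36W\rho^2$.
So at most $36W\rho^2\phi$ such pairs are separated by $S$ and have their first vertex within distance $\rho$ of $U$.

Call $x$ {\em heavy} if $S$ contains at least half of $\Lambda(x,\rho)$.
If $U$ contained adjacent vertices of which exactly one is heavy, then by (c) their balls would supply at least $(W\rho/20)^2$ separated pairs, contrary to our assumption on $\phi$.
So, after exchanging $(S,A)$ with $(\bV \setminus S,B)$ if necessary, every $x \in U$ has at least half of $\Lambda(x,\rho)$ outside $S$.
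Counting pairs again gives
\[ |S \cap U| \le 720 \rho \phi \le \min(N/2, W^4) . \]
Let $S'$ be the union of the connected components of $S$ that meet $A$.
They are too small to reach the boundary of $U$.
So $k \le |S'| \le N/2$, and every edge leaving $S'$ is counted by $\phi$. Now apply (b) to $S'$.
\end{proof}

The second fact comes from Hutchcroft's form \cite{hutch} of the Aizenman--Kesten--Newman argument \cite{AKN}.
We include the short proof for finite graphs.

\begin{Lemma}
\label{L-two}
Fix $d$, $r$ and $p_1 > 0$.
The probability that a given ball of radius $r$ meets two distinct clusters of size at least $M$ tends to $0$ as $M \to \infty$,
uniformly over finite transitive graphs of degree at most $d$ and edge probabilities $p \ge p_1$.
\end{Lemma}

\begin{proof}
Color each vertex green independently with probability $1/M$, and call a cluster green if it has a green vertex.
For a cluster $K$ let $\chi(K) = \sum (p - \omega_e)$, summed over the edges with an end in $K$.
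Whether $e$ has an end in a green cluster does not depend on $\omega_e$.
So the number $H$ of edges joining two distinct green clusters satisfies
\[ p\, \Ex H = \Ex \sum_{K \ \mathrm{green}} \chi(K) \le N\, \Ex \frac{|\chi(K_o)|}{\max(|K_o|,M)} . \]
Exploring $K_o$ edge by edge exhibits $\chi(K_o)$ as a martingale with increments bounded by $1$, stopped after at most $d|K_o|$ steps.
Hence $\Ex[\,|\chi(K_o)|;\, |K_o| \le j\,] \le \sqrt{dj}$, and summing over $j = 2^iM$ gives $p\, \Ex H \le 5N\sqrt{d/M}$.
Every orbit of edges has size at least $N/2$, and two clusters of size at least $M$ are both green with probability at least $1/3$.
So a given edge joins two distinct clusters of size at least $M$ with probability at most $30p^{-1}\sqrt{d/M}$.

If the ball meets two such clusters, open its edges one at a time in a fixed order, and stop just before the two clusters merge.
This produces the preceding event at an edge of the ball. It costs a factor at most $jp^{-j}$, where $j$ is the number of edges in the ball.
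\end{proof}

\subsection{Step 3: Connections at distance polynomial in the width.}

In Steps 3--5 assume that (\ref{hypo}) holds and that $G_n \to G$ locally.
We drop the index $n$ from $N$ and $W$, and put $R := W^7$.
Note that the time $t$ below is strictly smaller than $t_0$.

\begin{Proposition}
\label{P-local}
Let $t_0 \in (0,\infty]$ have $\theta(t_0) > 0$, and let $\eps > 0$.
There are $t < t_0$ and $m_0$ such that the following holds in $G_n$ at time $t$, for all large $n$.
For every vertex $o$ and every $B \subseteq \Lambda(o,R)$ with $|B| \ge W^{1/8}$,
\begin{align*}
\Pr(x \con B) &\ge \theta(t_0) - \eps && \mbox{for all } x \in \Lambda(o,R), \\
\Pr(T \ncon B) &\le \eps && \mbox{for all connected } T \subseteq \Lambda(o,R) \mbox{ with } |T| \ge m_0 .
\end{align*}
\end{Proposition}

\begin{proof}
Put $p_0 = 1 - e^{-t_0}$ and $\eta = \min(\eta_0(1/2000), \eps/2)$.
We consider only times at which edges have probability at least $p_0/2$.
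Choose constants in the following order.
\begin{enumerate}
\item Take $m_0$ such that, at time $t_0$, every set of $m_0$ vertices of $G$ meets an infinite cluster with probability at least $1 - \eta/4$.
To see that this is possible, choose $j$ with $(1-\theta(t_0))^j \le \eta/8$, and then $r$ with $j\, \Pr(r \le |K_o| < \infty) \le \eta/8$.
A large enough set contains $j$ points $x$ at mutual distances above $2r$, and for these the events $|K_x| \ge r$ are independent.
Put $m = 3dm_0$ and $\zeta = \eta/(2m_0)$.
\item Take a fourth power $k_0$, large in terms of $d$, $m$ and $p_0$, with $\exp(-k_0^{1/8}/2) \le \zeta/3$.
\item Take $M_1$ such that a ball of radius $k_0$ in $G_n$ meets two clusters of size at least $M_1$ with probability at most $\zeta/3$ (Lemma \ref{L-two}).
\item Take $0<h_0 \le 1$ with $2h_0M_1 d^{k_0+1} \le \zeta/3$, and then $M \ge M_1$ with $e^{-h_0M} \le \zeta$.
\item Take $t < t_0$ such that, in $G_n$ at time $t$ for all large $n$, we have $\Pr(|K_x| \ge M) \ge \theta(t_0) - \eta/2$, and every connected set of $m_0$ vertices meets a cluster of size at least $M$ with probability at least $1 - \eta/2$.
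This is possible because these events depend only on balls of bounded radius.
\end{enumerate}

Form a weighted graph as follows.
Replace each edge of $G_n$ by three parallel edges of weight $t/3$.
Add a vertex $g$, joined to every vertex by an edge of weight $h \le h_0$, and to every vertex of $B$ by a further edge of weight $h_0$.
Write $\Pr_h$ for percolation on this graph and $F_h(A)$ for $F(A,g)$.
The word ``cluster'' and the symbol $K_x$ still refer to $G_n$, without $g$.
If $K_A$ is the union of the clusters meeting $A$, then $e^{-F_h(A)} = \Ex \exp(-h|K_A| - h_0|K_A \cap B|)$.
So by Jensen's inequality
\begin{equation}
F_{h/2}(A) \ge F_h(A)/2 .
\label{half}
\end{equation}

Let $\mathrm H(h,r)$ be the statement
\[ \Pr_h(|K_x| \ge M,\ x \ncon g) \le \zeta \quad \mbox{for all } x \in \Lambda(o,r) . \]
By the choice of $M$, $\mathrm H(h_0,2R)$ holds.
By the choices of $t$ and $\zeta$, $\mathrm H(h,r)$ implies
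\begin{equation}
\Pr_h(T \ncon g) \le \eta \quad \mbox{for connected } T \subseteq \Lambda(o,r) \mbox{ with } |T| \ge m_0 .
\label{flat}
\end{equation}
We will prove that
\begin{equation}
\mathrm H(h,r) \ \Longrightarrow\ \mathrm H(h/2,\, r - 2W^5) \qquad \mbox{for } R + 2W^5 \le r \le 2R .
\label{induct}
\end{equation}
By (\ref{hypo}) we have $\lceil 2 \log_2 N \rceil \le W$, so (\ref{induct}) can be applied $\lceil 2 \log_2 N \rceil$ times.
This gives $\mathrm H(h,R)$ with $h \le N^{-2}$.
The probability that any of the added edges of weight $h$ is open is then at most $1/N$, and both assertions of the proposition follow.

To prove (\ref{induct}), assume $\mathrm H(h,r)$.
A trail leaves any vertex at most $3d$ times along the tripled edges.
So an $m$-segment either contains $g$ or is a connected set of at least $m_0$ vertices of $G_n$.
By (\ref{flat}), condition (i) of Proposition \ref{P-trails}, with target $\{g\}$, holds for all trails in $\Lambda(o,r) \cup \{g\}$.

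Put $k_{i+1} = k_i^2$, and let $i^*$ be the last index with $k_{i^*} \le W^{1/8}$.
Put $r_{i^*} = r - W^5$ and $r_i = r_{i+1} - k_i^6$, so that $r_0 \ge r - W^5 - W$.
We show by downward induction on $i$ that
\begin{equation}
F_h(A) \ge k_i^{1/8} \quad \mbox{for all } A \subseteq \Lambda(o,r_i) \mbox{ with } |A| \ge k_i .
\label{down}
\end{equation}
Write $k = k_i$ and $\Phi = k^{1/4}$. We may assume $|A| = k$.
It suffices to verify the hypotheses of Proposition \ref{P-trails} for some $\ell \le k^{144}$, because then $F_h(A) \ge k^{1/4 - 144/2000} - 1 \ge k^{1/8}$.

{\em The case $i = i^*$.}
Apply Lemma \ref{L-geom}(d) to disjoint subsets of $A$ and $B$ of size $\lfloor k/2 \rfloor$.
At most $d$ of the resulting paths share an endpoint, so we can keep $\Phi$ of them with distinct ends in $B$.
Extend these to $g$ by the edges of weight $h_0$.
Their lengths are at most $|\Lambda(2R)| \le 6W^8 \le k^{144} =: \ell$, since $k \ge W^{1/16}$.
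Here $q$ depends on $h_0$, which is harmless because $\ell \to \infty$ with $n$.

{\em The case $i < i^*$.}
Take $\ell = k^6$ and $q = p_0/6$.
The walk around a spanning tree of $G_n$ has $2N-2$ steps, uses each edge at most twice, and leaves each vertex at most $d$ times.
Cut it into pieces of length $\ell$.
There are at least $2dk$ pieces, so their starting points include $k$ distinct vertices outside $A$.
By Lemma \ref{L-geom}(d), applied to the whole graph, there are $\Phi$ edge-disjoint paths from $A$ to distinct starting points.
Continue each path along its piece, and stop after $\ell$ steps in all.
No edge of $G_n$ is used more than three times, so we obtain $\Phi$ edge-disjoint trails in the tripled graph.
They lie in $\Lambda(o,r_{i+1})$.
Any $\sqrt\ell = k^3$ positions on a trail include at least $k^2$ distinct vertices, so (\ref{down}) for $i+1$ gives condition (ii).

This proves (\ref{down}).
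Now take $x \in \Lambda(o,r-2W^5)$ and $A = \Lambda(x,k_0)$.
If $|K_x| \ge M$ and $x \ncon g$, then one of the following occurs:
$A \ncon g$;
or $A$ meets two clusters of size at least $M_1$;
or a cluster of size below $M_1$ meets $A$ and has an open edge to $g$.
Under $\Pr_{h/2}$ each has probability at most $\zeta/3$.
For the first this follows from (\ref{half}), (\ref{down}) and the choice of $k_0$, and for the others from the choices of $M_1$ and $h_0$.
This proves (\ref{induct}).
\end{proof}

\subsection{Step 4: Sprinkling.}

The next lemma is a finite version of the supercritical sharpness theorem of \cite{DERST}.
The argument is theirs. We repeat it because we need it for two finite clusters, with constants that do not depend on the graph.

\begin{Lemma}
\label{L-sprinkle}
Given $0 < \delta \le t < \infty$ there is $\eta_1 > 0$, and for each $m$ there is $c_1 > 0$, such that the following holds in every finite graph with unit weights.
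Let $x,y$ be vertices and let $B$ be a possible value of $K_y(t)$.
Call a set $S$ {\em linked} if it is disjoint from $B$ and is joined to $B$ by $\Phi$ edge-disjoint paths, all of whose $m$-segments $T$ satisfy $\Pr(T \ncon B) \le \eta_1$ under the unconditioned law at time $t$.
Then
\[ \Pr\bigl(K_x(t+3\delta) \mbox{ is linked} \mid K_y(t) = B\bigr) \le \exp(-\delta \lfloor c_1\Phi \rfloor/2) . \]
\end{Lemma}

\begin{proof}
Choose $\eta_1$ independently of $m$, and then an integer $r$, so that
\begin{equation}
\eta_1^{1/2} + \eta_1^{\delta/2t} + \bigl(1 - (1-e^{-\delta})^{m+1}\bigr)^r \le 1 - e^{-\delta/2} .
\label{round}
\end{equation}
Put $c_1 = 1/(r+1)$ and $j = \lfloor c_1\Phi \rfloor$.
Condition throughout on $K_y(t) = B$.
Let $\EE$ be the event that $K_x(t+3\delta)$ and $K_y(t+2\delta)$ are disjoint and have at least $j$ edges between them.
Reveal $K_y(t+2\delta)$, and then the cluster of $x$ at time $t+3\delta$ in the graph with that set deleted.
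On $\EE$, at least $j$ edges between these two sets stay closed for a further time $\delta$.
So $\Pr(\EE) \le e^{-\delta j}$, and it suffices to show that
\begin{equation}
\Pr(\EE \mid K_x(t+3\delta) = S) \ge e^{-\delta j/2} \quad \mbox{for every linked } S .
\label{touch}
\end{equation}

The conditioning in (\ref{touch}) involves only edges with an end in $S$.
On the other edges, the Poisson points in $[0,t]$, $(t,t+\delta]$ and $(t+\delta,t+2\delta]$ form three independent layers.
We may assume that the $\Phi$ paths meet $S$ only in their first vertices.
Starting from $U = B$, we grow a set $U \subseteq K_y(t+2\delta)$ in at most $j$ rounds.
We stop if a round fails, or once there are $j$ edges between $U$ and $S$.
Before each round, the first layer has been examined only on edges with an end in $U$, the second only on $r$ paths per earlier round, and the third only on edges with both ends in $U$.

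For a set $T$ disjoint from $S$, let $K(T)$ be the set of vertices connected to $T \setminus U$ at time $t$ in the graph with $S \cup U$ deleted.
In a fresh percolation at time $t$, consider the two increasing events
\[ \{K(T) \mbox{ contains a neighbor of } S\}, \qquad \{T \mbox{ meets } U, \mbox{ or an edge from } K(T) \mbox{ to } U \mbox{ is open}\} . \]
Say that $T$ is {\em near $S$}, or {\em near $U$}, if the respective event has probability at least $1 - \eta_1^{1/2}$.
If $T \con B$ then one of the two events occurs.
So by Harris's inequality, every $m$-segment of our paths that avoids $S$ is near $S$ or near $U$.

At least $r$ of the paths are so far unused and do not start with an edge from $S$ to $U$.
Follow such a path $v_0,v_1,\ldots$ up to its first vertex $v_b$ in $U$, and put $T_i = \{v_{\max(1,i-m)},\ldots,v_i\}$.
Then $T_1$ is near $S$, $T_b$ is near $U$, and every $T_i$ is near one or the other.
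So some $T_i \cup T_{i+1}$, a subpath with at most $m+1$ edges, is near both.

Examine the second layer on $r$ such subpaths, one from each of $r$ paths, and look for one, $T$, that is entirely open.
Then explore $K(T)$ in the first layer. It contains a neighbor of $S$ except with probability $\eta_1^{1/2}$.
If $T$ does not meet $U$, examine the third layer on the edges from $K(T)$ to $U$.
Their number $H$ satisfies $\Ex e^{-tH} \le \eta_1^{1/2}$, so they are all closed with probability $\Ex e^{-\delta H} \le \eta_1^{\delta/2t}$.

By (\ref{round}), all this succeeds with conditional probability at least $e^{-\delta/2}$.
In that case $K(T) \subseteq K_y(t+2\delta)$, and adding $K(T)$ to $U$ increases the number of edges between $U$ and $S$.
This proves (\ref{touch}).
\end{proof}

\subsection{Step 5: Proof of (a) and (b).}

Put $k = \lceil \max(\log^4 N, W^{1/8}) \rceil$, so that $k \le W^4$ for large $n$.
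In Proposition \ref{P-local}, average over a uniformly random $B \subseteq \Lambda(x,R)$ of size $\lceil W^{1/8} \rceil$.
A cluster of size below $k$ meets $B$ with probability at most $k|B|/\min(R,N) \to 0$.
So at the time $t < t_0$ given there,
\begin{equation}
\liminf_n \Pr(|K_x| \ge k) \ge \theta(t_0) - \eps .
\label{large}
\end{equation}
Let $\theta_M(t)$ be the probability that $|K_o(t)| \ge M$ in $G$. It equals the same probability in $G_n$ for large $n$.
Since $k \to \infty$, (\ref{large}) gives $\theta(t) = \inf_M \theta_M(t) \ge \theta(t_0) - \eps$.
So $\theta$ is left-continuous on $(0,\infty]$.
It is also right-continuous, being an infimum of continuous increasing functions.

Now let $t_0 < \infty$ have $\theta(t_0) > 0$, and let $0<\delta \le t_0$.
The conclusions of Proposition \ref{P-local} and (\ref{large}) hold at time $t_0$ by monotonicity, for every $\eps$.
Use the former with $\eps = \eta_1$ from Lemma \ref{L-sprinkle}.
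Call $x$ {\em rich} if $|K_x(t_0)| \ge k$.

Suppose that $x$ and $y$ are rich, at distance at most $R/2$, and not connected at time $t_0 + 3\delta$.
Then $K_x(t_0+3\delta)$ and $K_y(t_0)$ are disjoint, and each has at least $k$ vertices in $\Lambda(y,R/2+k)$.
By Lemma \ref{L-geom}(d) they are joined inside $\Lambda(y,R)$ by $\Phi = \lceil c \min(k^{1/3},W) \rceil$ edge-disjoint paths.
Proposition \ref{P-local}, applied to $K_y(t_0) \cap \Lambda(y,R)$, shows that $K_x(t_0+3\delta)$ is linked, with $m = m_0$.
By (\ref{hypo}) we have $\Phi/\log N \to \infty$.
So Lemma \ref{L-sprinkle} and a union bound show that, with probability tending to $1$, there is no such pair $x,y$.

If $D \le R/2$, this puts all rich vertices in one cluster at time $t_0+3\delta$.
If $D > R/2$, every ball of radius $R/5$ contains at least $W^2$ points at mutual distances above $2k$, and these are rich independently.
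By (\ref{large}) and a union bound, with probability tending to $1$ every such ball contains a rich vertex.
Chaining along paths, we again find all rich vertices in one cluster.
Therefore $\liminf_n \Ex C_n(t_0+3\delta)/N \ge \theta(t_0)$, and by left-continuity
\begin{equation}
\liminf_n \Ex C_n(t)/N \ge \theta(t) \quad \mbox{for all } t .
\label{lower}
\end{equation}

Let $N_M(t)$ be the number of vertices in clusters of size at least $M$.
For fixed $M$ and large $n$ it has mean $N\theta_M(t)$ and variance $O(N)$.
By monotonicity in $t$, it follows that $\sup_t |N_M(t)/N - \theta_M(t)| \to_p 0$.
Moreover
\begin{equation}
C_n(t) + C^{[2]}_n(t) \le N_M(t) + 2M .
\label{upper}
\end{equation}
Letting $M \to \infty$ in (\ref{upper}) and comparing with (\ref{lower}) gives $C_n(t)/N \to_p \theta(t)$ for each $t$.
The convergence is uniform, because $C_n$ is monotone and $\theta$ is continuous on $[0,\infty]$. This is (b).
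By Dini's theorem $\theta_M \to \theta$ uniformly, so (\ref{upper}) gives (a) for locally convergent sequences.
Passing to subsequences gives (a) in general.

\subsection{Step 6: Proof of (c).}

Pass to a subsequence on which $W = O(\log N)$, and put $r = \lfloor D/20 \rfloor$.
By Lemma \ref{L-geom}(c), $|\Lambda(r/2)|/N$ is bounded away from $0$.
Let $\EE_x$ be the event that some $z \in \Lambda(x,r)$ is connected to a vertex at distance $r$ from $z$.
It depends only on the edges in $\Lambda(x,2r)$.
Choose $t_n$ so that $\Pr(\EE_x) = 1/2$ at time $t_n$, and fix $x,y$ at distance $D$.

{\em There are two long clusters.}
The sphere of radius $10r$ about $x$ is covered by a bounded number $j$ of balls $\Lambda(z,r)$ centered on it.
By Harris's inequality and independence, with probability at least $2^{-j-2}$ both $\EE_x$ and $\EE_y$ occur while none of these $\EE_z$ does.
In that case there are two distinct clusters, each containing two vertices at distance $r$ in $G_n$.

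{\em We have $t_nW = O(\log N)$.}
Otherwise, along a subsequence, we can choose integers $3 \le b_n \le \log^2 N$ with $b_nW/\log N \to \infty$ and $t_n/b_n \to \infty$.
The Cartesian product of $G_n$ with a cycle of length $b_n$ has bounded degree and satisfies (\ref{hypo}).
By part (b), along a further subsequence its largest cluster at time $t_n/b_n$ has density tending to $1$.
Declare an edge of $G_n$ open if one of its $b_n$ copies is open. This is percolation on $G_n$ at time $t_n$.
It has a cluster of density tending to $1$, which must meet both $\Lambda(x,r)$ and $\Lambda(y,r)$.
This contradicts $\Pr(\EE_x) = 1/2$.

{\em Long clusters are giant.}
Fix $z$, and let $Z_i$ be the set of vertices at distance $i$ from $z$ that are connected to $z$ inside $\Lambda(z,i)$.
Given the edges inside that ball, $K_z$ is confined to it with probability at least $e^{-t_nd|Z_i|}$.
If $K_z$ reaches distance $r$ and has at most $\eps N$ vertices, then $|Z_i| \le 2\eps N/r \le 50\eps W$ for at least $r/2$ values of $i<r$.
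For a small fixed $\eps$, the probability of this is at most
\[ \bigl(1 - e^{-50 d \eps t_n W}\bigr)^{r/2} \le (1 - N^{-1/2})^{r/2} = o(1/N) . \]
So, apart from an event of probability $o(1)$, both long clusters have more than $\eps N$ vertices. This proves (c).

\section{Discussion}

\subsection{The incipient time}

Aldous \cite{aldous} showed, for general weighted graphs, that the time at which a giant starts to form is close to some deterministic value.
For the graphs of Theorem \ref{T1} we can identify that value.
Write $T^*_n(s) = \inf\{t : C_n(t) \ge s|\bV_n|\}$.

\begin{Corollary}
Assume (\ref{hypo}) and that $G_n \to G$ locally.
Then $T^*_n(s) \to_p \theta^{-1}(s)$ for each $0<s<1$.
If $s_n \downarrow 0$ slowly enough, then $T^*_n(s_n) \to_p \inf\{t : \theta(t) > 0\}$.
\end{Corollary}

Indeed, $\theta$ is strictly increasing where it is positive, by \cite[Theorem 2.38]{grimmett}.
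So the first claim follows from Theorem \ref{T1}(b), and the second by a diagonal argument.

\subsection{An example}
\label{sec:example}

The exponent in Theorem \ref{T2} cannot be $o(1/L)$.
For a large integer $b$, let $q \sim 1/b$ solve $(1-q^2)^b = 1-q$.
Let $H_0$ be a single edge, closed with probability $q$.
Let $H_{j+1}$ consist of $b$ units in series, each unit being two copies of $H_j$ in parallel.
By induction, the two ends of $H_j$ are disconnected with probability $q$.

A junction between units of $H_j$ reaches neither end of $H_j$ with probability at most $q^2$.
So every vertex of $H_b$ reaches an end of $H_b$ except with probability $\eta = 2bq^2 \sim 2/b$.
Let $A$ and $B$ be the two ends and let $Y$ consist of the other vertices, so that $|Y| \le (2b)^b$.
Every cut between the ends has at least $2^b$ edges. Hence every partition has
\[ F(A',B')/F(A,B) \ge 2^b \ge |Y|^{\log 2/\log(2b)} , \]
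while $L \sim \log b$.

\subsection{A conjecture}

Theorem \ref{T2} and Proposition \ref{P-trails} hold for arbitrary weights, but our deduction of Theorem \ref{T1} uses bounded degree.
We expect the following for general weights, and have not proved it.

\begin{Conjecture}
Consider vertex-transitive weighted graphs with $|\bV_n| \to \infty$, and suppose that $\Pr(C_n^{[2]}(1) \ge \eps|\bV_n|) \ge \eps$ for some fixed $\eps>0$.
Then there are cuts of weight at most $|\bV_n|^{o(1)}$ with a proportion of the vertices bounded away from $0$ on each side.
\end{Conjecture}

\end{document}
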